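\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\no}{\nabla^{\circ}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The affine mean curvature flow of convex surfaces]{Global existence and convergence for the affine mean curvature flow of convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K59, 35J96, 53A15, 53E40}
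\keywords{Affine mean curvature, affine area, fourth order flow, Pick invariant, ellipsoid}

\begin{abstract}
The affine mean curvature flow is the gradient flow of affine area. It is a fourth order parabolic equation whose stationary solutions are the affine maximal surfaces. Andrews proved in 1999 that it deforms every smooth strictly convex closed plane curve into an expanding ellipse. We prove the corresponding theorem for surfaces, with no smallness, symmetry or regularity assumption on the initial data. Every convex body in $\R^3$ is the initial value of a smooth solution which exists for all positive time and is asymptotic to an expanding ellipsoid. The proof rests on a new monotonicity formula for the total Pick invariant. It yields a curvature estimate which depends only on the initial volume.
\end{abstract}
\maketitle

\section{Introduction and the main result}

This paper concerns the parabolic counterpart of the prescribed affine mean curvature equation. An \emph{ovaloid} is a smooth closed convex surface $M\subset\R^3$ with Gauss curvature $K>0$. Its affine area is $\cA=\int_MK^{1/4}\,dS$. Let $\xi$ be its inward affine normal and $H$ its affine mean curvature, normalized so that $H=1$ on the unit sphere. The \emph{affine mean curvature flow} is
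\begin{equation}\label{flow}
\p_tX=-H\xi,
\end{equation}
understood up to reparametrization. Up to a constant factor, it is the direction of steepest increase of $\cA$ in the natural affine invariant $L^2$ metric. It commutes with all volume preserving affine maps. Where the surface is the graph of a convex function $u$, it reads
\begin{equation}\label{graph}
u_t=\tfrac16(\det D^2u)^{1/4}\,L[u],\qquad L[u]=U^{ij}w_{ij},\qquad w=(\det D^2u)^{-3/4},
\end{equation}
where $(U^{ij})$ is the cofactor matrix of $D^2u$. If $\cE$ is an ellipsoid of volume $4\pi/3$ centered at the origin, then
\begin{equation}\label{exact}
x_0+\big(3(t+t_0)\big)^{1/3}\cE
\end{equation}
is a solution. The basic question is whether all solutions behave in this way.

\smallskip
\noindent{\bf Problem.} {\it Does the flow \eqref{flow} keep an arbitrary ovaloid smooth and strictly convex for all time, and does its shape converge to an ellipsoid?}
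\smallskip

The earlier work falls into three groups.
\begin{itemize}
\item \emph{The equation $L[u]=0$.} Calabi \cite{Ca82} showed that locally convex critical surfaces of the affine area are local maxima. The affine Bernstein problem for surfaces was solved by Trudinger--Wang \cite{TW00} and, for complete affine metrics, by Li--Jia \cite{LJ}. The recent preprints \cite{O1,O2} treat hypersurfaces of dimensions $3$ to $10$.
\item \emph{The equation $L[u]=f$.} Its second boundary value problem was introduced by Trudinger--Wang \cite{TW05} and solved under successively weaker assumptions by Trudinger--Wang \cite{TW08}, Chau--Weinkove \cite{CW} and Le \cite{Le}. The last paper allows any $f\in L^p$ with $p$ larger than the dimension. These works split the equation into a Monge--Amp\`ere equation for $u$ and a linearized Monge--Amp\`ere equation for $w$, and apply maximum principles.
\item \emph{The flow.} Andrews \cite{An99} solved the Problem for closed convex curves in the plane. We know of no global result for surfaces. The affine normal flow $\p_tX=\xi$, which also converges to ellipsoids \cite{An96}, is a different equation. It has order two and satisfies a comparison principle.
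\end{itemize}

The elliptic theory does not apply directly to \eqref{graph}, because the role of $f$ is played by the unknown speed. The gradient structure bounds the space-time integral of $H^2$, but this bound is supercritical. Other fourth order geometric flows suggest no general answer. The Calabi flow converges on Riemann surfaces \cite{Chr,St}, but can become singular in high dimension \cite{O3}. The Willmore flow of spheres converges for small energy \cite{KS}, but not for all data \cite{Blatt}.

\subsection{The main result}
We solve the Problem, and we allow the initial surface to be the boundary of any convex body, that is, of any compact convex set with interior points. By a solution we always mean a smooth family of ovaloids $M_t=\p\Omega_t$ moving by \eqref{flow}. We write $h(\cdot,t)$ for the support function of $M_t$.

\begin{thm}\label{mainthm}
Let $\Omega_0\subset\R^3$ be a convex body.
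\begin{itemize}
\item[(i)] If $\p\Omega_0$ is an ovaloid, then \eqref{flow} has a unique solution on $[0,\infty)$ with $M_0=\p\Omega_0$.
\item[(ii)] In general, there is a solution on $(0,\infty)$ such that $\Omega_t\to\Omega_0$ in the Hausdorff metric as $t\to0$.
\item[(iii)] For every solution on $(0,\infty)$ there are $x_0\in\R^3$, $t_0\in\R$ and an ellipsoid $\cE$ of volume $4\pi/3$ centered at the origin such that, for all $k\ge0$ and $\e>0$,
\[
\Big\|h(\cdot,t)-\langle x_0,\cdot\rangle-\big(3(t+t_0)\big)^{1/3}h_{\cE}\Big\|_{C^k(\Sp)}=O\big(t^{-5/3+\e}\big)\qquad\text{as }t\to\infty .
\]
\end{itemize}
\end{thm}

Thus $(3t)^{-1/3}M_t\to\cE$ smoothly. Even without rescaling, the distance from $M_t$ to the exact solution \eqref{exact} tends to zero.

Theorem \ref{mainthm} is deduced from a priori estimates. Let $g$ be the Blaschke metric, $d\mu$ its area form, $A$ the cubic form, $J=\frac12|A|^2$ the Pick invariant, and $B$ the affine shape operator. Put
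\[
S=B-Hg,\qquad \cP=\int_MJ\,d\mu,\qquad \Theta=|A|^2+|B|+\sum_{j=1}^3|\nabla^jH|^{2/(j+2)} .
\]
Norms and covariant derivatives refer to $g$. We denote by $\no T$ the totally symmetric trace-free part of $\nabla T$, and we set $(A\cdot S)_i=A_{ijk}S^{jk}$.

\begin{thm}\label{keythm}
Let $M_t$, $0\le t<T$, be a solution, and let $V_0$ be the volume enclosed by $M_0$. There are an absolute constant $C$ and, for each $\e\in(0,1)$, a constant $C_\e$ depending only on $\e$, such that
\begin{align}
\frac{d\cP}{dt}&=-\frac14\int_{M_t}\Big(|\no S|^2+|\nabla H-A\cdot S|^2\Big)\,d\mu,\label{mono}\\
\max_{M_t}\Theta&\le t^{-1/2}\exp\big(C(1+V_0/t)\big)\qquad\text{for }t>0,\label{curv}\\
\cP(t)&\le C_\e\,(V_0/t)^{4-\e}\qquad\text{for }t\ge V_0 .\label{decay}
\end{align}
\end{thm}

In particular, the time needed to become nearly ellipsoidal is bounded by a fixed multiple of the initial volume, whatever the initial shape.

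\begin{rem}\label{ancient}
There is no solution by ovaloids on $(-\infty,0]$.
\end{rem}

\subsection{On the rates and the assumptions}

\begin{rem}\label{rates}
Linearize the flow at the expanding sphere. Spherical harmonics of degrees $0$, $1$ and $2$ correspond to changing $t_0$, $x_0$ and $\cE$ in \eqref{exact}. The slowest remaining mode has degree $3$ and decays exactly like $t^{-5/3}$. This is the exponent in Theorem \ref{mainthm}(iii).
\end{rem}

We do not prove uniqueness for nonsmooth initial data. Our method is specific to surfaces, where $\cP$ is scale invariant and the cancellation behind \eqref{mono} takes place. We leave the Problem open for hypersurfaces of dimension at least three.

\subsection{On the proof of the estimates}
The functional $\cP$ is the classical projective area. Its first variation is well known; see \cite{Sa,LSZH}. Along \eqref{flow} it gives
\[
-2\cP'=\int\big(|\nabla H|^2-H|S|^2\big)\,d\mu,
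\]
which has no evident sign. The key observation is that the right side is the integral of a sum of squares. The Codazzi equation for $B$ produces a bad term $-J|S|^2$, and the curvature $H+J$ in the Bochner formula for $S$ cancels it exactly. Bochner formulas for $A$ and $B$ have been standard in affine geometry since Calabi \cite{Ca58}. What is new here is this cancellation and its use for the flow.

Since $\dv A=-S$, the dissipation in \eqref{mono} controls $\|S\|_{L^2}$. On a time interval where $\cP^2$ drops very little, the surface is therefore almost an affine sphere. Affine spheres expand under the flow, and so their curvature decays. Consequently each doubling of $t^{1/2}\max\Theta$ costs a definite amount of $\cP^2$. Finally, the enclosed volume satisfies $V'=4\pi-\cP$. Together with the affine isoperimetric inequality, this bounds $\cP(t)$ in terms of $V_0/t$ alone. The proof uses no Bernstein theorem for affine maximal surfaces.

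\section{Proof of the a priori estimates}

Unless stated otherwise, $C$ and $c$ are positive absolute constants, and $C_k$ depends only on $k$. We write $\|\cdot\|$ for the norm of $L^2(M_t,d\mu)$.

\subsection{The equation for the support function}
We refer to \cite{LSZH,NS} for the classical facts in this subsection. For a function $f$ on $\Sp$, let $r[f]=\nabla^2_{\Sp}f+fg_{\Sp}$. Parametrize an ovaloid by its Gauss map, and put
\[
r=r[h]>0,\qquad \lambda=(\det r)^{-1/4}=K^{1/4}.
\]
Extend $h$ and $\lambda$ to $\R^3\setminus\{0\}$ as homogeneous functions of degree one. Then $X=Dh$ and $\xi=-D\lambda$, and on $\Sp$ we have
\[
g=r/\lambda,\qquad B=r[\lambda]/\lambda,\qquad H=\tfrac12\tr_gB,\qquad d\mu=\lambda^{-3}d\sigma,
\]
where $d\sigma$ is the round area form. The flow \eqref{flow} becomes
\begin{equation}\label{supp}
h_t=\lambda H .
\end{equation}
All time derivatives below are taken at a fixed point of $\Sp$.

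A hemisphere is covered by the coordinate $y\in\R^2\mapsto(y,-1)$. Let $v(y)=h(y,-1)$, write $\lambda(y)$ for $\lambda(y,-1)$, and put $\ell=\log\lambda$. In this chart
\begin{equation}\label{chart}
\lambda=(\det D^2v)^{-1/4},\quad g_{ij}=\frac{v_{ij}}\lambda,\quad B_{ij}=\frac{\lambda_{ij}}\lambda,\quad
A_{ijk}=\frac{v_{ijk}+\ell_iv_{jk}+\ell_jv_{ik}+\ell_kv_{ij}}{2\lambda}.
\end{equation}
With $(v^{ij})=(D^2v)^{-1}$, equation \eqref{supp} is $v_t=\frac12\lambda v^{ij}\lambda_{ij}$. Expanding gives
\begin{equation}\label{pde}
v_t+\tfrac18\lambda^2v^{ij}v^{kl}v_{ijkl}=Q(D^2v)[D^3v,D^3v],
\end{equation}
where $Q$ is a quadratic form depending smoothly on $D^2v>0$. So \eqref{supp} is quasilinear and strictly parabolic. Every ovaloid is the initial value of a unique solution on a maximal time interval \cite{MM}.

The equation is invariant under $h\mapsto ah$, $t\mapsto a^3t$. This scaling multiplies $g$ by $a^{3/2}$ and $\Theta$ by $a^{-3/2}$. It leaves $\cP$, $t\Theta^2$ and $V_0/t$ unchanged.

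The conormal connection $\bar\nabla$ has Christoffel symbols $-\ell_i\delta_j^k-\ell_j\delta_i^k$. By \eqref{chart}, the tensor $\bar\nabla g=2A$ is symmetric and trace-free, so $\bar\nabla=\nabla-A$. The tensor $\bar\nabla B$ is also symmetric. If $\kappa$ is the Gauss curvature of $g$, the Gauss and Codazzi equations are
\begin{equation}\label{GC}
\kappa=H+J,\qquad \dv A=-S,\qquad \dv S=\nabla H+A\cdot S .
\end{equation}
The last of these is the trace of the symmetry of $\bar\nabla B$. By the Gauss--Bonnet theorem,
\begin{equation}\label{GB}
\int H\,d\mu=4\pi-\cP .
\end{equation}
We also use Blaschke's affine isoperimetric inequality for the enclosed volume $V$,
\begin{equation}\label{iso}
\cA^2\le12\pi V,
\end{equation}
and the fact that an ovaloid with $A\equiv0$ is an ellipsoid.

\subsection{The monotonicity formula}

\begin{lem}\label{bochner}
On every ovaloid,
\begin{gather}
|A\cdot S|^2=J|S|^2,\label{alg}\\
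\|\dv S\|^2=\|\no S\|^2+2\int\kappa|S|^2d\mu,\qquad \|S\|^2\ge6\int\kappa J\,d\mu,\label{boch}\\
\Delta J\ge6(H+J)J-2\langle A,\no S\rangle,\label{simons}\\
\|S\|^4\le2\cP\,\|\no S\|^2 .\label{interp}
\end{gather}
\end{lem}

\begin{proof}
At a given point, choose an orthonormal frame with $A_{111}=-A_{122}=a$ and $A_{112}=A_{222}=0$. Write $S_{11}=-S_{22}=p$ and $S_{12}=q$. Then $J=2a^2$, $|S|^2=2(p^2+q^2)$ and $A\cdot S=(2ap,-2aq)$. This proves \eqref{alg}.

A symmetric trace-free $k$-tensor $T$ on a surface, with $k=2$ or $3$, satisfies
\begin{equation}\label{weitz}
|\nabla T|^2=|\no T|^2+|\dv T|^2,\qquad \Delta T=2\no\dv T+k\kappa T .
\end{equation}
To see this, write $T=\operatorname{Re}\tau$, where $\tau$ is a section of the $k$th power of the canonical bundle, and split $\nabla=\nabla'+\nabla''$ by type. The real part of $\nabla'\tau$ is $\no T$. The real part of $\nabla''\tau$ is orthogonal to it and has norm $|\dv T|$. Moreover $\operatorname{Re}\tr\nabla'\nabla''\tau=\no\dv T$, and the Ricci identity reads $\tr(\nabla''\nabla'-\nabla'\nabla'')\tau=k\kappa\tau$. These facts give \eqref{weitz}.

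Pair the second formula in \eqref{weitz} with $T$, integrate, and use the first. The result is
\[
\|\dv T\|^2=\|\no T\|^2+k\int\kappa|T|^2d\mu .
\]
Taking $T=S$ and $T=A$ proves \eqref{boch}. Inequality \eqref{simons} follows from $\Delta J=|\nabla A|^2+\langle A,\Delta A\rangle$, \eqref{weitz} and \eqref{GC}. Finally, since $A$ is symmetric and trace-free,
\[
\|S\|^2=-\int\langle\dv A,S\rangle\,d\mu=\int\langle A,\no S\rangle\,d\mu\le(2\cP)^{1/2}\|\no S\| .\qedhere
\]
\end{proof}

For a function $\phi$ on the surface, define
\[
\cM\phi=\frac{r[\lambda\phi]}{\lambda}=\bar\nabla^2\phi+\phi B=\nabla^2\phi+A(\nabla\phi,\cdot,\cdot)+\phi B,\qquad
\cD\phi=\tr_g\cM\phi=\Delta\phi+2H\phi .
\]

\begin{lem}\label{variation}
Under a variation $\dot h=\lambda\phi$,
\begin{gather}
\dot r=\lambda\cM\phi,\qquad \dot\lambda=-\tfrac14\lambda\,\cD\phi,\qquad \dot H=-\tfrac18\cD^2\phi-\tfrac12\langle B,\cM\phi\rangle,\label{var1}\\
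\dot V=\int\phi\,d\mu,\qquad \dot\cA=\frac32\int H\phi\,d\mu,\qquad \dot\cP=-\frac12\int\big(\langle\nabla H,\nabla\phi\rangle-|S|^2\phi\big)\,d\mu .\label{var2}
\end{gather}
\end{lem}

\begin{proof}
The first formula is the definition of $\cM$. The second follows from $\lambda=(\det r)^{-1/4}$. Differentiating $2H=\tr(r^{-1}r[\lambda])$ gives $2\dot H=-\langle B,\cM\phi\rangle+\cD(\dot\lambda/\lambda)$, which is the third.

Next, $\dot V=\int\dot h\det r\,d\sigma=\int\phi\,d\mu$. The variation of $d\mu=\lambda^{-3}d\sigma$ is $\frac34\cD\phi\,d\mu$, and this gives $\dot\cA$. By \eqref{GB} and the identity $\int\cD^2\phi\,d\mu=2\int H\cD\phi\,d\mu$,
\[
-\dot\cP=\int\Big(\dot H+\frac34H\cD\phi\Big)d\mu=\frac12\int\big(H\cD\phi-\langle B,\cM\phi\rangle\big)d\mu=-\frac12\int\langle S,\cM\phi\rangle\,d\mu .
\]
Integration by parts gives
\[
\int\langle S,\cM\phi\rangle\,d\mu=\int\big(-\langle\dv S-A\cdot S,\nabla\phi\rangle+|S|^2\phi\big)\,d\mu,
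\]
and $\dv S-A\cdot S=\nabla H$ by \eqref{GC}.
\end{proof}

\begin{proof}[Proof of \eqref{mono}]
Put $\alpha=\dv S$ and $\beta=A\cdot S$, so that $\nabla H=\alpha-\beta$. Pointwise,
\[
|\alpha-\beta|^2=\tfrac12|\alpha|^2-|\beta|^2+\tfrac12|\alpha-2\beta|^2 .
\]
By \eqref{boch}, \eqref{GC} and \eqref{alg},
\[
\tfrac12\|\alpha\|^2-\|\beta\|^2=\tfrac12\|\no S\|^2+\int(H+J)|S|^2d\mu-\int J|S|^2d\mu .
\]
The terms containing $J$ cancel, and $\alpha-2\beta=\nabla H-A\cdot S$. Hence
\[
\int\big(|\nabla H|^2-H|S|^2\big)\,d\mu=\tfrac12\|\no S\|^2+\tfrac12\|\nabla H-A\cdot S\|^2 .
\]
Now apply \eqref{var2} with $\phi=H$.
\end{proof}

We record the consequences that will be used. By \eqref{mono} and \eqref{interp},
\begin{equation}\label{diss}
-\frac d{dt}\cP^2\ge\frac14\|S\|^4 .
\end{equation}
By \eqref{var2}, \eqref{GB} and the Cauchy--Schwarz inequality,
\begin{equation}\label{VA}
V'=4\pi-\cP,\qquad (\cA^2)'=3\cA\int H^2d\mu\ge3(4\pi-\cP)^2 .
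\end{equation}
In particular $V$ is convex in $t$, $\cA$ is increasing, and
\begin{equation}\label{Aupper}
\cA(t)^2\le12\pi(V_0+4\pi t).
\end{equation}

\begin{lem}\label{Pbound}
For $t>0$ we have $\cP(t)\le4\pi+(4\pi V_0/t)^{1/2}$.
\end{lem}

\begin{proof}
We may assume $\cP(t)>4\pi$. Then $\cP\ge\cP(t)>4\pi$ on $[0,t]$, so $V(t)\le V_0$. By \eqref{VA} and \eqref{iso},
\[
3t(\cP(t)-4\pi)^2\le\cA(t)^2\le12\pi V_0.\qedhere
\]
\end{proof}

\subsection{Regularity under a curvature bound}
The next two lemmas are stated for the bound $\Theta\le2$ on a time interval of length one. By scaling, they hold for any bound and any length, with constants depending on these two numbers.

\begin{lem}\label{reg}
Suppose that a solution satisfies $\Theta\le2$ for $-1\le t\le0$. There is an absolute constant $\varrho\in(0,\frac12)$ such that the following statements hold.
\begin{itemize}
\item[(a)] Given a point of $M_0$, there is a volume preserving affine map after which this point corresponds to $y=0$ and
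\[
\tfrac12I\le D^2v\le2I,\qquad \|v\|_{C^k(\mathcal Q)}\le C_k\qquad\text{on }\mathcal Q=\{|y|\le\varrho,\ -\varrho\le t\le0\}.
\]
In particular, all covariant derivatives of $A$ and $B$ are bounded on $M_0$. Also, every geodesic disc of radius $1$ in $M_0$ has affine area at least $c$.
\item[(b)] If $M_0$ lies in the Euclidean ball $B_R(0)$, then $\|h(\cdot,0)\|_{C^k(\Sp)}\le C(k,R)$ and $r\ge c(R)g_{\Sp}$ at $t=0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Send the point to the origin, a $g$-orthonormal tangent frame to $(e_1,e_2)$, and $\xi$ to $e_3$. This affine map preserves volume. At $(y,t)=(0,0)$ we then have
\[
v=0,\qquad Dv=0,\qquad D^2v=I,\qquad D\lambda=0 .
\]
Let $Z=(D^2v,D\lambda)$. Wherever $|Z-(I,0)|\le\frac12$, the function $\lambda$ is comparable to $1$ and $g$ is comparable to the Euclidean metric. At such points, \eqref{chart} and the bounds for $A$ and $B$ control $D^3v$ and $D^2\lambda$. By \eqref{var1},
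\[
\p_tD^2v=\lambda\cM H,\qquad \p_tD\lambda=-\tfrac14D(\lambda\,\cD H).
\]
These are bounded as well, because $\Theta$ controls three derivatives of $H$. Thus $|D_yZ|+|\p_tZ|\le C$ wherever $|Z-(I,0)|\le\frac12$. By continuity along segments issuing from $(0,0)$, both inequalities hold on a cylinder of absolute size. On this cylinder $v$ and $Dv$ are bounded, since $v_t=\lambda H$ and $Dv_t=D(\lambda H)$ are bounded.

Hence \eqref{pde} is a uniformly parabolic linear equation for $v$, with Lipschitz coefficients and bounded right side. The interior $L^p$ estimates \cite{So} bound $v_t$ and $D^4v$ in $L^p$ for every finite $p$ on a smaller cylinder. By the parabolic Sobolev embedding, $D^3v$ is then bounded in a H\"older space. The interior Schauder estimates \cite{So}, applied to \eqref{pde} and to its derivatives, give all the remaining bounds.

(b) After the normalization in (a), the surface contains the graph of the Legendre transform of $v(\cdot,0)$ over a disc of radius $\varrho/2$. The Hessian of this function lies between $\frac12I$ and $2I$. So the normalized body contains a ball of radius $c$.

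Since the original body lies in $B_R(0)$, the inverse of the normalizing map has linear part bounded by $C(R)$. Its determinant is $\pm1$, so the normalizing map and its inverse are both bounded in terms of $R$. The estimates of (a) therefore transfer to $h$ near every point of $\Sp$.
\end{proof}

\begin{lem}\label{umbilic}
Suppose that $\Theta\le2$ for $-1\le t\le0$, and let $\eta=\cP(-1)^2-\cP(0)^2$. Then on $M_0$,
\begin{equation}\label{small}
|\nabla^kS|+|\nabla^{k+1}H|\le C_k\eta^{1/8}\quad(k\ge0),\qquad \big|\p_tH+\tfrac32H^3\big|\le C\eta^{1/8}.
\end{equation}
At a maximum point of $J$ on $M_0$,
\begin{equation}\label{Jmax}
J(J+H)\le C\eta^{1/8}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{diss}, $\int_{-1}^0\|S\|^2dt\le2\eta^{1/2}$. So $\|S\|_{L^2(\mathcal Q)}\le C\eta^{1/4}$ in each chart of Lemma \ref{reg}. All derivatives of $S$ are bounded in $\mathcal Q$, and interpolation gives
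\[
\|S\|_{C^k(\mathcal Q)}\le C_k\|S\|_{L^2(\mathcal Q)}^{1/2}\le C_k\eta^{1/8}.
\]
The bounds for the derivatives of $H$ follow from $\nabla H=\dv S-A\cdot S$.

Now take $\phi=H$ in \eqref{var1}. The terms containing neither $S$ nor a derivative of $H$ add up to $-\frac12H^3-H^3$. This proves the last estimate in \eqref{small}. Finally, \eqref{Jmax} follows from \eqref{simons}, since $\Delta J\le0$ at a maximum point.
\end{proof}

\subsection{The curvature estimate}

\begin{lem}\label{cost}
There are absolute constants $T_0\ge2$ and $\e_0>0$ with the following property. If $\Theta\le2$ for $-T_0\le t\le0$ and $\max_{M_0}\Theta\ge1$, then
\[
\cP(-T_0)^2-\cP(0)^2\ge\e_0 .
\]
\end{lem}

\begin{proof}
Let $\eta=\cP(-T_0)^2-\cP(0)^2$. Since $\cP$ is monotone, \eqref{small} holds with this $\eta$ at every time in $[1-T_0,0]$. At each fixed point of $\Sp$ we therefore have $\p_t|H|\le-|H|^3$ whenever $|H|^3\ge C\eta^{1/8}$. Comparison with this ordinary differential equation gives
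\[
\max_{M_0}|H|\le(T_0-1)^{-1/2}+C\eta^{1/24}.
\]
By \eqref{Jmax},
\[
\max_{M_0}J\le\max_{M_0}|H|+C\eta^{1/16}.
\]
The remaining terms of $\Theta$ are controlled by \eqref{small}. So if $T_0$ is a sufficiently large absolute constant and $\eta$ is sufficiently small, then $\max_{M_0}\Theta<1$. This contradicts the hypothesis.
\end{proof}

\begin{lem}\label{curvP}
Every solution on $[0,T)$ satisfies
\[
t\max_{M_t}\Theta^2\le\exp\big(C(1+\cP(0)^2)\big).
\]
\end{lem}

\begin{proof}
Let $m(t)=\max_{M_t}\Theta$ and $\Lambda_k=2\cdot4^kT_0$ for $k\ge0$. The function $tm(t)^2$ is continuous and vanishes at $t=0$. Let $t_k$ be the first time at which it equals $\Lambda_k$, if there is such a time.

On $[t_k/2,t_k]$ we have $m(t)^2\le2m(t_k)^2$. Rescale so that $m(t_k)=1$. Then $t_k=\Lambda_k\ge2T_0$, and Lemma \ref{cost} applies. In the original scale, it says that $\cP^2$ drops by at least $\e_0$ on
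\[
I_k=\big[(1-T_0/\Lambda_k)\,t_k,\ t_k\big].
\]

We next bound the overlap of these intervals. In the scale $m(t_k)=1$, Lemma \ref{reg}(a) gives a uniform modulus of continuity in time for $\Theta$ at its maximum point. So there is an absolute $\delta\in(0,1)$ such that $m\ge\frac34$ on $[t_k-\delta,t_k]$. On this interval $tm(t)^2>\Lambda_k/4$. Thus, for $k\ge1$ and in any scale,
\[
t_{k-1}\le(1-\delta/\Lambda_k)\,t_k .
\]
Fix an integer $j\ge1$ with $4^{j-1}\delta\ge T_0$. For $k\ge j$,
\[
t_{k-j}\le(1-\delta/\Lambda_{k-j+1})\,t_{k-j+1}\le(1-T_0/\Lambda_k)\,t_k .
\]
Hence $I_k,I_{k-j},I_{k-2j},\dots$ have disjoint interiors. Adding the drops of $\cP^2$, we see that $t_k$ can exist only if $k\le j\cP(0)^2/\e_0$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{curv}]
Apply Lemma \ref{curvP} with initial time $t/2$. By Lemma \ref{Pbound}, $\cP(t/2)^2\le C(1+V_0/t)$.
\end{proof}

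\subsection{Decay of the total Pick invariant}

\begin{proof}[Proof of \eqref{decay}]
By scaling we may assume $V_0=1$. In this proof, $o(1)$ denotes a quantity which tends to zero as $t\to\infty$ at a rate independent of the solution.

\emph{Step 1: bounded geometry.} For $t\ge2$, consider the rescaled solution
\[
h^{(t)}(\cdot,s)=t^{-1/3}h(\cdot,ts),\qquad \tfrac12\le s\le1 .
\]
By \eqref{curv} it satisfies $\Theta\le C$, so Lemmas \ref{reg} and \ref{umbilic} apply to it. By Lemma \ref{reg}(a) and \eqref{Aupper}, its affine area at $s=1$ lies between $c$ and $C$. Since unit discs have area at least $c$, its intrinsic diameter is at most $C$.

In particular $V(t)\ge\cA(t)^2/12\pi\ge ct$. By the convexity of $V$, there is an absolute $t_*\ge2$ such that
\begin{equation}\label{Hpos}
\int H\,d\mu=V'(t)\ge\frac{V(t)-1}t\ge c\qquad\text{for }t\ge t_* .
\end{equation}

\emph{Step 2: $\cP=o(1)$.} Let $\eta(t)=\cP(t/2)^2-\cP(t)^2$. By \eqref{small} and the diameter bound,
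\[
t^{1/2}\osc H\le C\eta(t)^{1/8}.
\]
If $t\ge t_*$ and $\eta(t)$ is below a small absolute constant, then \eqref{Hpos} gives $t^{1/2}H\ge c$ everywhere. In that case \eqref{Jmax} and the area bound give
\begin{equation}\label{good}
\cP(t)+t^{1/2}\big(\max J+\osc H\big)\le C\eta(t)^{1/8}.
\end{equation}

By Lemma \ref{Pbound}, $\sum_{i\ge0}\eta(2^it_*)\le\cP(1)^2\le C$. Thus, for each $\delta>0$, one of the first $C/\delta+1$ terms of this sum is at most $\delta$. By \eqref{good} and the monotonicity of $\cP$, it follows that $\cP(t)=o(1)$. Then $\eta(t)=o(1)$ as well, and the whole left side of \eqref{good} is $o(1)$.

Let $\bar H=(4\pi-\cP)/\cA$ be the mean value of $H$. By \eqref{VA},
\begin{equation}\label{Aprime}
(\cA^2)'=3(4\pi-\cP)^2+3\cA\int(H-\bar H)^2d\mu .
\end{equation}
The right side is $48\pi^2+o(1)$. Writing $b=(3t)^{-1/2}$, we conclude that
\[
H=(1+o(1))b,\qquad J=o(1)b,\qquad \kappa=(1+o(1))b .
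\]

\emph{Step 3: the rate.} If $\cP$ vanishes at some time, it vanishes from then on. So assume $\cP>0$. By \eqref{boch} and \eqref{interp},
\[
\|S\|^2\ge(6-o(1))\,b\,\cP,\qquad \|\no S\|^2\ge\frac{\|S\|^4}{2\cP}\ge(3-o(1))\,b\,\|S\|^2 .
\]
Using \eqref{boch} again, and then \eqref{alg},
\[
\|\dv S\|^2\ge(5-o(1))\,b\,\|S\|^2,\qquad \|A\cdot S\|^2=o(1)\,b\,\|S\|^2 .
\]
Since $\nabla H-A\cdot S=\dv S-2A\cdot S$, formula \eqref{mono} gives
\[
-\cP'\ge(2-o(1))\,b\,\|S\|^2\ge(12-o(1))\,b^2\,\cP=\frac{4-o(1)}{t}\,\cP .
\]
Together with $\cP\le C$ for $t\ge1$, this proves \eqref{decay}. The proof of Theorem \ref{keythm} is complete.
\end{proof}

\section{Proof of the main theorem}

By \eqref{supp} and \eqref{var1}, every solution satisfies
\begin{equation}\label{speed}
|\p_t\log\lambda|\le C\Theta^2,\qquad |\p_th|\le\lambda\Theta\qquad\text{on }\Sp .
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm}(i)]
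Suppose that the maximal existence time $T$ is finite. By \eqref{curv}, $\Theta$ is bounded on $[T/2,T)$. By \eqref{speed}, the surfaces stay in a fixed ball. Lemma \ref{reg}(b) then bounds $h$ in every $C^k(\Sp)$ and bounds $r$ from below, uniformly as $t\to T$. By \eqref{supp}, $h(\cdot,t)$ converges smoothly to the support function of an ovaloid. Short time existence continues the solution past $T$, a contradiction. Uniqueness is part of the short time theory.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}(ii)]
Choose bodies $\Omega^j$, bounded by ovaloids, which converge to $\Omega_0$ in the Hausdorff metric \cite{Sch}. Let $\Omega^j_t$ be the corresponding solutions from (i). Their initial volumes are bounded, so \eqref{curv} holds uniformly in $j$.

The Euclidean normal speed is $\lambda H$, and the Euclidean area form is $\lambda^{-4}d\sigma$. Every point of the symmetric difference $\Omega^j_t\triangle\Omega^j$ is crossed by the moving surface. By the area formula and \eqref{var2},
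\[
|\Omega^j_t\triangle\Omega^j|\le\int_0^t\!\!\int|H|\,d\mu\,ds\le\Big(\int_0^t\!\!\int H^2d\mu\,ds\Big)^{1/2}\big(t\cA_j(t)\big)^{1/2}\le\cA_j(t)\,t^{1/2}.
\]
By \eqref{Aupper}, therefore,
\begin{equation}\label{L1}
|\Omega^j_t\triangle\Omega_0|\le|\Omega^j\triangle\Omega_0|+C(\Omega_0)\,t^{1/2}\qquad\text{for }t\le1 .
\end{equation}

On the set of convex bodies, the volume of the symmetric difference induces the Hausdorff topology \cite{SW}. So there is $t_1>0$ such that the bodies $\Omega^j_t$, for $t\le t_1$ and large $j$, lie in a fixed ball. By \eqref{curv} and Lemma \ref{reg}(b), the support functions $h^j$ are bounded in every $C^k$, and $r[h^j]$ is bounded below, on compact subintervals of $(0,t_1]$. By \eqref{speed} and Lemma \ref{reg}(b) again, the same holds on compact subintervals of $(0,\infty)$.

The equation bounds the time derivatives. Hence a subsequence converges smoothly to a solution $\Omega_t$ on $(0,\infty)$. By \eqref{L1}, $|\Omega_t\triangle\Omega_0|\le C(\Omega_0)t^{1/2}$ for $t\le1$. So $\Omega_t\to\Omega_0$ in the Hausdorff metric.
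\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}(iii)]
After a shift of time, we may assume that the solution is smooth at $t=0$. Constants may now depend on the solution. Fix any $\nu\in(1,2)$.

The rescaled surfaces with support functions $h^{(t)}(\cdot,1)$ have charts with uniform bounds of all orders. By \eqref{decay}, they satisfy $\|A\|=O(t^{-2+\e})$ for every $\e>0$. Interpolation shows that $A$ and all its covariant derivatives are $O(t^{-\nu})$ on these surfaces. By \eqref{GC}, the same holds for $S$ and $\nabla H$. In the original scale, this gives
\[
|S|+\osc H=O(t^{-1/2-\nu}),\qquad |\nabla^2H|+|A||\nabla H|=O(t^{-1-\nu}).
\]
By \eqref{Aprime}, $(\cA^2)'=48\pi^2+O(t^{-2\nu})$. So there is $t_0\in\R$ such that, with $\tau=t+t_0$,
\[
\cA^2=48\pi^2\tau+O(t^{1-2\nu}),\qquad H=(3\tau)^{-1/2}\big(1+O(t^{-\nu})\big),\qquad \Big|\cM H-\frac g{3\tau}\Big|=O(t^{-1-\nu}).
\]

Let $\hat r=(3\tau)^{-1/3}r$. Since $\p_tr=\lambda\cM H$ and $r=\lambda g$, we have $|\p_t\hat r|_{\hat r}=O(t^{-1-\nu})$. Hence
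\[
\hat r=r_\infty+O(t^{-\nu})
\]
for a continuous positive definite tensor $r_\infty$ on $\Sp$. Put $\lambda_\infty=(\det r_\infty)^{-1/4}$. Then
\[
h_t=\lambda H=(3\tau)^{-2/3}\big(\lambda_\infty+O(t^{-\nu})\big).
\]
Integrating in time, we find a continuous function $f$ on $\Sp$ such that
\begin{equation}\label{expansion}
h=(3\tau)^{1/3}\lambda_\infty+f+O(t^{1/3-\nu}).
\end{equation}

In particular, $(3\tau)^{-1/3}h\to\lambda_\infty$ uniformly. By Lemma \ref{reg}(b), the convergence is smooth, and $\lambda_\infty$ is the support function of an ovaloid $\cE$ with $r[\lambda_\infty]=r_\infty$. This ovaloid has $A\equiv0$, so it is an ellipsoid. It satisfies $h_\cE=K_\cE^{1/4}$, which means that it is centered at the origin and has volume $4\pi/3$.

Apply the operator $r[\cdot]$ to \eqref{expansion} in the sense of distributions. Since $r[h]-(3\tau)^{1/3}r_\infty=O(t^{1/3-\nu})$ tends to zero, we get $r[f]=0$. Thus $f=\langle x_0,\cdot\rangle$ for some $x_0\in\R^3$.

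The remainder in \eqref{expansion} is $O(t^{1/3-\nu})$ in $C^0$ and $O(t^{1/3})$ in every $C^k$. The data $t_0$, $x_0$ and $\cE$ do not depend on $\nu$, and $\nu<2$ is arbitrary. Interpolation now gives the stated estimate.
\end{proof}

\section{Proofs of the remarks}

\begin{proof}[Proof of Remark \ref{ancient}]
Suppose that there is such a solution. By \eqref{VA},
\[
3\int_{-\infty}^0(4\pi-\cP)^2\,dt\le\cA(0)^2 .
\]
Since $\cP$ is monotone, it tends to $4\pi$ as $t\to-\infty$. In particular it is bounded. Apply Lemma \ref{curvP} with an initial time tending to $-\infty$. This gives $\Theta\equiv0$ on $M_0$. Then $H\equiv0$ and $\cP(0)=0$, contrary to \eqref{GB}.
\end{proof}

\begin{proof}[Proof of Remark \ref{rates}]
Let $Y$ be a spherical harmonic of degree $l$, and put $m=(l-1)(l+2)$. On the unit sphere, $\cD Y=-mY$. By \eqref{var1}, the linearization of $\lambda H$ there is
\[
-\tfrac18\cD^2Y-\tfrac34\cD Y=\tfrac18m(6-m)Y .
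\]
On the sphere of radius $(3t)^{1/3}$, scaling multiplies this by $(3t)^{-1}$. So the linearized flow has the solutions $t^{m(6-m)/24}\,Y$. For $l=0,1,2,3$, the exponents are $-\frac23$, $0$, $\frac13$ and $-\frac53$. They decrease for larger $l$. The first three modes are the derivatives of \eqref{exact} with respect to $t_0$, $x_0$ and $\cE$.
\end{proof}

\end{document}
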